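# Modeling electricity loads: ARMA models with log-concave noise

Claude

*Autonomous unpublished manuscript*

**Abstract.** Deseasonalized California loads have been described by an ARMA model with hyperbolic noise, with the coefficients taken from the Gaussian likelihood. We study the fit obtained by maximizing the likelihood over the coefficients and over all log-concave noise densities. This estimator needs no smoothing and is known to be consistent. We prove that it is asymptotically normal and efficient whenever the noise is log-concave with finite Fisher information, and that its likelihood ratio has a chi-square limit. Under the law reported for California, the asymptotic variances are at least 27% below those of the Gaussian fit.

## 1. Introduction

Generation has to be scheduled before demand is known, so participants in a power market depend on statistical models of the load. Nowicka-Zagrajek and Weron [1] built one for California in two steps. They fitted an ARMA(1,6) process to deseasonalized load returns by the Gaussian likelihood, and then fitted a hyperbolic law to the residuals. Hyperbolic noise was later found to suit other demand data as well [2].

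This procedure has two weaknesses. If the noise is not Gaussian, the first step wastes information. The second step commits the user to one parametric family.

The first weakness can be removed by adaptive estimators, which are asymptotically as accurate as if the noise density were known [3,4]. They require bandwidths and trimming constants. Kernel smoothing also enters recent proposals for regression [5] and for system identification [6].

There is a way to avoid these choices. Hyperbolic densities are log-concave, as are the Gaussian, Laplace and logistic ones, and the likelihood can be maximized over this whole class. Dümbgen, Samworth and Schuhmacher [7] introduced that estimator for regression, and Chen [8] extended it to ARMA models. Both papers prove consistency, and Chen leaves the limit distribution open. In the related symmetric location model, Laha [9] obtained the rate $n^{-2/5}$ for the maximum likelihood estimator, and proved efficiency for trimmed one-step estimators under a smoothness condition. The obstacle she identifies is the behavior of the estimated score in the tails. Censored regression has been studied under a different constraint, a log-concave survival function [10]. To our knowledge, even $\sqrt n$-consistency of the estimators of [7,8] has not been established.

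In this paper we show that both estimators are efficient. Apart from log-concavity, the only condition on the noise is that its Fisher information be finite.

## 2. Preparation of the likelihood

For a nonconstant vector $x\in\mathbb R^n$ let
$$\ell(x)=\max_g\sum_{t=1}^n\log g(x_t),$$
where $g$ runs over the log-concave densities. Adding a constant to all coordinates does not change $\ell$. Write $g_x$ for the maximizer, $G_x$ for its distribution function and $Q_x$ for the empirical law of $x$. We use three results of [7].

* **(F1)** (Theorems 2.2 and 2.7, Remark 2.10.) The support of $g_x$ is $[x_{(1)},x_{(n)}]$, and $\log g_x$ is continuous and piecewise linear on it. The laws $G_x$ and $Q_x$ have equal means. Moreover $\int(y-z)_+\,dG_x(z)\le\int(y-z)_+\,dQ_x(z)$ for all $y$, with equality at the knots of $\log g_x$.
* **(F2)** (Theorem 2.15.) The functional $L(Q)=\sup_g\int\log g\,dQ$ is continuous in the Wasserstein distance $W_1$ at every nondegenerate $Q$ with a finite mean. If $Q_x$ tends in $W_1$ to a law with log-concave density $f$, then $g_x\to f$ in $L^1$ and locally uniformly inside the support of $f$.
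* **(F3)** (Theorem 3.5.) For such $Q$ and any nondegenerate $R$ with a finite mean, $L(Q*R)<L(Q)$.

Our first step is to rewrite $\ell$ as a rank criterion. Let $\mathcal J$ be the class of positive concave functions on $(0,1)$, extended by $J(0)=J(1)=0$. It contains the density quantile function $J_x=g_x\circ G_x^{-1}$. For $J\in\mathcal J$ put
$$a_i(J)=J\Big(\frac{i-1}n\Big)-J\Big(\frac in\Big),\qquad D_J(x)=\sum_{i=1}^na_i(J)\,x_{(i)}=\int J\,d\nu_x,$$
where $\nu_x$ has mass $x_{(k+1)}-x_{(k)}$ at $k/n$, $1\le k<n$. The scores $a_i(J)$ are nondecreasing and sum to zero, so $D_J$ is Jaeckel's dispersion [11].

By concavity, $J(u)/u$ is nonincreasing and $J(u)/(1-u)$ is nondecreasing. Hence $\sup J\le2J(1/2)$, and
$$J(u)\le3J(v)\quad(u\le v\le\tfrac23),\qquad |a_i(J)|\le 2J(i/n)/i\quad(i\le\tfrac{2n}3).\tag{1}$$

**Lemma 1.** *We have $\ell(x)=n\int_0^1\log J_x$. For every $J\in\mathcal J$,*
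$$D_J(x)\ge\int_0^1J/J_x,\tag{2}$$
*with equality for $J=J_x$. Consequently*
$$\ell(x)=n\max_{J\in\mathcal J}\Big\{\int_0^1\log J+1-D_J(x)\Big\}.\tag{3}$$

*Proof.* On its support, $\log g_x$ is an affine function plus a linear combination of the functions $(y-\cdot)_+$ with $y$ a knot. So (F1) gives $\ell(x)/n=\int g_x\log g_x=\int_0^1\log J_x$.

Let $A(v)=\int_0^v(G_x^{-1}-Q_x^{-1})$. Every law $Q$ with a finite mean satisfies
$$\int_0^vQ^{-1}=\max_y\Big\{vy-\int(y-z)_+\,dQ(z)\Big\},\tag{4}$$
and the maximum is attained at $y=Q^{-1}(v)$. By (F1), therefore, $A\ge0$, and $A(G_x(y))=0$ at every knot $y$.

We have $dA'=du/J_x-d\nu_x$. Near $0$, $A'=O(u)$, $A=O(u^2)$ and $J'=O(1/u)$, and likewise near $1$. Two integrations by parts thus leave no boundary terms:
$$D_J(x)-\int_0^1J/J_x=\int_{(0,1)}A\,d(-J')\ge0 .$$
For $J=J_x$ the measure $d(-J')$ is carried by the points $G_x(y)$ with $y$ a knot, where $A$ vanishes. Finally, (3) follows from (2) and $\log r\le r-1$. ∎

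Formula (3) is related to the maximum entropy dual of Koenker and Mizera [12]. Concave density quantile functions are also central in [5], and rank procedures with estimated monotone scores go back to van Eeden [13].

## 3. Fitting ARMA processes

We observe $X_1,\dots,X_n$ from the stationary solution of $\phi_0(B)X_t=\theta_0(B)Z_t$, where $B$ is the backward shift. For $\vartheta=(\phi_1,\dots,\phi_p,\theta_1,\dots,\theta_q)$ write $\phi(z)=1-\sum\phi_jz^j$ and $\theta(z)=1+\sum\theta_jz^j$. The true parameter $\vartheta_0$ has polynomials $\phi_0,\theta_0$. We make two assumptions.

* **(A)** $\vartheta_0$ is interior to a compact set $\Theta$ on which $\phi(z)\theta(z)\ne0$ for $|z|\le1$. The polynomials $\phi_0,\theta_0$ have no common zero, and their coefficients of orders $p$ and $q$ are not both zero.
* **(B)** The $Z_t$ are iid with a log-concave density $f$. This density is absolutely continuous on $\mathbb R$, and $I=\int\psi^2f<\infty$, where $\psi=-f'/f$.

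The noise may be skewed and its mean is arbitrary. By log-concavity all its moments are finite. We denote its variance by $\sigma^2$ and its distribution function by $F$.

Compute residuals from $\theta(B)\hat e_t(\vartheta)=\phi(B)X_t$ with zero initial values, and let $\hat\vartheta$ be any maximizer over $\Theta$ of
$$L_n(\vartheta)=\ell\big(\hat e_{n_0+1}(\vartheta),\dots,\hat e_n(\vartheta)\big).$$
If $f>0$ everywhere, as in the hyperbolic case, we take $n_0=0$, which gives exactly Chen's estimator. For general $f$ the initial values may push early residuals outside the support. We then discard $n_0$ of them, for any sequence with $n_0/\log n\to\infty$ and $n_0/n\to0$.

Let $\dot c_l\in\mathbb R^{p+q}$ collect the coefficients of $z^l$ in $z^j/\phi_0(z)$, $1\le j\le p$, and in $z^j/\theta_0(z)$, $1\le j\le q$. Put $\Gamma=\sum_{l\ge1}\dot c_l\dot c_l^{\top}$. Under (A) this matrix is positive definite, and the Gaussian estimator has asymptotic covariance $\Gamma^{-1}$ [14, Section 10.8]. The information bound for a known centered density $f$ is $(I\sigma^2\Gamma)^{-1}$ [3,4].

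**Theorem 1.** *Under (A) and (B),*
$$\sqrt n(\hat\vartheta-\vartheta_0)\to_dN\big(0,(I\sigma^2\Gamma)^{-1}\big),\qquad2\{L_n(\hat\vartheta)-L_n(\vartheta_0)\}\to_d\chi^2_{p+q}.$$
*If $\vartheta_0$ satisfies $k$ independent linear restrictions and $\tilde\vartheta$ maximizes $L_n$ subject to them, then $2\{L_n(\hat\vartheta)-L_n(\tilde\vartheta)\}\to_d\chi^2_k$.*

The proof rests on a quadratic expansion of the profile likelihood, of the kind studied in [15]. We derive it first for a general linear perturbation of the noise.

Let $Z=(Z_1,\dots,Z_n)$ satisfy (B) with mean zero. Let the presample $(Z_t)_{t\le0}$ be any sequence independent of $Z$, possibly depending on $n$, with uniformly bounded sixth moments. Fix $\rho\in(0,1)$. For $c=(c_l)_{l\ge1}$ put $\|c\|=\sup_l\rho^{-l}|c_l|$, $|c|^2=\sum c_l^2$ and
$$d_t=\sum_{l\ge1}c_lZ_{t-l},\qquad e_t=Z_t-d_t,\qquad e=(e_1,\dots,e_n).$$
Define also
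$$T_l=\frac1{\sqrt n}\sum_{t=1}^n\psi(Z_t)Z_{t-l},\qquad\Lambda_n(c)=\sqrt n\sum_lc_lT_l-\frac n2I\sigma^2|c|^2 .$$
The law of large numbers, applied to each lag and each pair of lags, gives uniformly in $c$
$$\frac1n\sum_td_t=o_P(1)\|c\|,\qquad\frac1n\sum_td_t^2=\sigma^2|c|^2+o_P(1)\|c\|^2.\tag{5}$$

**Proposition 1.** *(i) If $\varepsilon_n\to0$, then uniformly over $\|c\|\le\varepsilon_n$,*
$$\ell(e)-\ell(Z)\le\Lambda_n(c)+o_P(1)(1+n\|c\|^2).$$
*(ii) For a nonrandom sequence with $\|c\|=O(n^{-1/2})$, we have $\ell(e)-\ell(Z)=\Lambda_n(c)+o_P(1)$.*

To prove this, write $J_0=f\circ F^{-1}$ and $\hat J=J_Z$. By (B), $J_0$ is continuous on $[0,1]$ and vanishes at both ends. Also $J_0'=-\psi\circ F^{-1}$, so $\int J_0'^2=I$. The Cauchy–Schwarz inequality gives
$$\max\{J_0(u),J_0(1-u)\}\le\omega(u)\sqrt u,\qquad\omega(u)^2=\int_{\min(v,1-v)\le u}J_0'(v)^2\,dv,\tag{6}$$
and $\omega(u)\to0$ as $u\to0$. Hence $J_0J_0'\to0$ at both ends, and $\int J_0\,d(-J_0')=I$.

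Let $R_t$ be the rank of $Z_t$ in $Z$. Set
$$N_l(J)=\sum_ta_{R_t}(J)Z_{t-l},\qquad H_k=\sum_{t:R_t\le k}e_t-\sum_{i\le k}e_{(i)},\qquad\Pi(J)=n\int_0^1\Big(\frac J{\hat J}-1-\log\frac J{\hat J}\Big).$$
Both $H_k$ and $\Pi(J)$ are nonnegative. The next two lemmas are proved in the Appendix.

**Lemma 2.** *There are random variables $\xi_l\ge0$, depending on $n$, with $\sum_l\rho^l\xi_l=O_P(1)$ and the following properties.*

*(i) $|N_l(J)|\le\xi_l\sup J$ for all $l$ and all $J\in\mathcal J$.*

*(ii) If $\delta_n\to0$, then $|\sqrt nN_l(J)-T_l|\le o_P(1)\,\xi_l\sqrt{1+\Pi(J)}$, uniformly over $l$ and over all $J$ with $\Pi(J)\le n\delta_n$.*

**Lemma 3.** *For $\eta>0$, uniformly over $\eta n\le k\le(1-\eta)n$ and $\|c\|\le\varepsilon_n$,*
$$H_k\ge\tfrac n2\sigma^2|c|^2J_0(k/n)-o_P(1)(1+n\|c\|^2).$$

Lemma 2(ii) is what makes trimming unnecessary. By fitting the tails, a score function can gain only a small multiple of $\sqrt{1+\Pi}$ in the linear term, while it loses $\Pi$ in likelihood.

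*Proof of Proposition 1(i).* Take $J=J_e$ and $w_k=n\{a_{k+1}(J)-a_k(J)\}\ge0$. Summation by parts gives
$$nD_J(e)=nD_J(Z)-n\sum_lc_lN_l(J)+\sum_{k<n}w_kH_k .$$
Apply Lemma 1 to $e$ and to $Z$, using (2) for the latter. This yields
$$\ell(e)-\ell(Z)\le-\Pi(J)+n\sum_lc_lN_l(J)-\sum_{k<n}w_kH_k.\tag{7}$$

All limits below are in probability and uniform over $\|c\|\le\varepsilon_n$. Since $W_1(Q_e,Q_Z)\le n^{-1}\sum|d_t|\to0$, (F2) shows that $\ell(e)-\ell(Z)=o_P(n)$ and that $J\to J_0$ pointwise on $(0,1)$. In particular $\sup J=O_P(1)$. Now (7) and Lemma 2(i) give $\Pi(J)=o_P(n)$. So Lemma 2(ii) applies, and
$$\Big|n\sum_lc_lN_l(J)-\sqrt n\sum_lc_lT_l\Big|\le o_P(1)\sqrt n\|c\|\sqrt{1+\Pi(J)}\le\Pi(J)+o_P(1)(1+n\|c\|^2).\tag{8}$$

The measure with masses $w_k$ at $k/n$ is minus the second derivative of the linear interpolant of $J$. This interpolant is concave and tends to $J_0$, so the measure tends vaguely on $(0,1)$ to $d(-J_0')$. In the last sum of (7), drop the nonnegative terms with $k/n\notin[\eta,1-\eta]$ and apply Lemma 3 to the rest:
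$$\sum_kw_kH_k\ge\frac n2\sigma^2|c|^2\int_{(\eta,1-\eta)}J_0\,d(-J_0')-o_P(1)(1+n\|c\|^2).$$
The integral tends to $I$ as $\eta\to0$. Inserting this bound and (8) into (7) proves (i).

*Proof of (ii).* We apply (i) a second time, with the roles of $Z$ and $e$ exchanged. We use the standard local asymptotic normality expansion [3,4]: if $I<\infty$, the $d_t$ are predictable, $\max_t|d_t|\to_P0$ and $\sum d_t^2$ converges in probability to a constant, then
$$\lambda_n:=\sum_t\log\frac{f(Z_t-d_t)}{f(Z_t)}=\sum_td_t\psi(Z_t)-\frac I2\sum_td_t^2+o_P(1).$$
In our case $\max|d_t|=O_P(n^{-1/3})$. By (5), passing to subsequences if necessary, $\lambda_n=\Lambda_n(c)+o_P(1)$. Part (i) therefore says that $\ell(e)-\ell(Z)\le\lambda_n+o_P(1)$.

Let $P'$ be the law under which the presample keeps its distribution and $e_1,\dots,e_n$ are iid with density $f$, independently of it. Given the presample, the map $Z\mapsto e$ has unit Jacobian, so $\lambda_n$ is the log likelihood ratio of $P'$ to $P$. It is bounded in $P$-probability. Hence $P$ is contiguous to $P'$.

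Define $e_t=Z_t-d_t$ also for $t\le0$. Then $Z_t=e_t-\sum_lc_l^-e_{t-l}$, where $1-\sum c_l^-z^l=(1-\sum c_lz^l)^{-1}$. Cauchy's estimate on $|z|=\rho^{-1/2}$ gives $|c_l^-|\le Cn^{-1/2}\rho^{l/2}$. So under $P'$ the sequence $(e_t)$ and the filter $c^-$ satisfy our assumptions, with $\sqrt\rho$ in place of $\rho$. It follows that $\ell(Z)-\ell(e)\le-\lambda_n+o_{P'}(1)$. By contiguity this also holds under $P$, and the two inequalities give (ii). ∎

*Proof of Theorem 1.* Define $c(\vartheta)$ by
$$1-\sum_lc_l(\vartheta)z^l=\frac{\phi(z)\theta_0(z)}{\theta(z)\phi_0(z)}.$$
By (A), $c(\vartheta)=0$ only at $\vartheta_0$. By Cauchy's estimates there is $\rho<1$ for which $c$ is continuous in $\|\cdot\|$, and $c_l(\vartheta)=\dot c_l^\top(\vartheta-\vartheta_0)$ up to a remainder of norm $O(|\vartheta-\vartheta_0|^2)$. Uniformly on $\Theta$, the residual $\hat e_t(\vartheta)$ differs from the stationary residual $Z_t-\sum c_l(\vartheta)Z_{t-l}$ by at most $\rho^t$ times a finite random variable.

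Consistency follows as in [8]. The ergodic theorem and equicontinuity show that the empirical law of the residuals converges in $W_1$, uniformly on $\Theta$. By (F2), $L_n/n$ converges uniformly to a continuous function, and by (F3) this function has its only maximum at $\vartheta_0$. So $\hat\vartheta$ and $\tilde\vartheta$ exist with probability tending to one and are consistent.

Suppose for the moment that the residuals are exactly of the form $e$ in Proposition 1, with $c=c(\vartheta)$ and a stationary or constant presample. Put $h=\sqrt n(\vartheta-\vartheta_0)$ and
$$\mathcal I=I\sigma^2\Gamma,\qquad\Delta_n=\sum_l\dot c_lT_l,\qquad q_n(h)=h^\top\Delta_n-\tfrac12h^\top\mathcal Ih .$$
The martingale central limit theorem gives $\Delta_n\to_dN(0,\mathcal I)$. By Proposition 1(i), uniformly on any shrinking neighborhood of $\vartheta_0$,
$$L_n(\vartheta)-L_n(\vartheta_0)\le q_n(h)+o_P(1)(1+|h|^2).\tag{9}$$
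By part (ii), equality holds in (9) for each fixed $h$.

The left side of (9) is nonnegative at $\hat\vartheta$, so $\hat h=\sqrt n(\hat\vartheta-\vartheta_0)=O_P(1)$. For every finite set $\mathcal H$ we then have
$$\max_{\mathcal H}q_n-o_P(1)\le L_n(\hat\vartheta)-L_n(\vartheta_0)\le q_n(\hat h)+o_P(1).$$
Taking for $\mathcal H$ fine nets of large balls gives $q_n(\hat h)=\max q_n+o_P(1)$. Therefore
$$\hat h=\mathcal I^{-1}\Delta_n+o_P(1),\qquad2\{L_n(\hat\vartheta)-L_n(\vartheta_0)\}=\Delta_n^\top\mathcal I^{-1}\Delta_n+o_P(1).$$
The same argument applies on a subspace of codimension $k$. Twice the difference of the two maxima of $q_n$ is the squared length of a rank $k$ orthogonal projection of $\mathcal I^{-1/2}\Delta_n$. This gives all three limits.

It remains to obtain (9), with equality for fixed $h$, for the actual residuals.

*Discarded residuals.* Since $\sum|a_i(J)|\le2\sup J$, formula (3) implies
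$$|\ell(x)-\ell(x')|\le2n\max(\sup J_x,\sup J_{x'})\max_t|x_t-x_t'|.$$
On shrinking neighborhoods of $\vartheta_0$ the two suprema are $O_P(1)$ by (F2). Passing to the stationary residuals thus changes $L_n$ by $O_P(n\rho^{n_0})=o_P(1)$. Centering the noise shifts all stationary residuals equally and does not change $\ell$.

*Positive density and $n_0=0$.* Put $Z_t^*=\hat e_t(\vartheta_0)$ for $t\ge1$ and $Z_t^*=0$ for $t\le0$. Then $\hat e_t(\vartheta)=Z_t^*-\sum c_l(\vartheta)Z^*_{t-l}$ exactly. If $(Z_t^*)_{t\ge1}$ had the product law $P_0=f^{\otimes\mathbb N}$, Proposition 1 would apply after centering, with a constant presample.

In fact $Z_t^*=Z_t+\iota_t$, where $(\iota_t)$ is square summable and depends only on $(Z_s)_{s\le0}$. Shepp's theorem [16] states that, for $f>0$ and $I<\infty$, a square summable shift of $P_0$ is equivalent to $P_0$. So the law of $(Z^*_t)_{t\ge1}$ has a density with respect to $P_0$, and all $o_P$ statements carry over.

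The limit law of $\Delta_n$, computed from $Z^*$, carries over as well. Indeed, that density is approximated in $L^1(P_0)$ by a function of finitely many coordinates, and $\Delta_n$ is within $o_P(1)$ of a function of the remaining ones. ∎

Loads are often regressed on outside variables, and the same proof covers the regression estimator of [7].

**Theorem 2.** *Let $X_t=b_0^\top V_t+Z_t$, where (B) holds. Let the $V_t\in\mathbb R^k$ be iid and independent of the noise, with finite sixth moments and nonsingular covariance $\Sigma$. Then any maximizer $\hat b$ of $\ell\big((X_t-b^\top V_t)_{t\le n}\big)$ satisfies $\sqrt n(\hat b-b_0)\to_dN(0,(I\Sigma)^{-1})$, and twice the log likelihood ratio tends in law to $\chi^2_k$.*

*Proof.* Consistency follows from [7, Theorems 3.6 and 3.7], applied conditionally on the covariates. After an affine change we may assume $EV_t=0$ and $\Sigma=\sigma^2\mathrm{Id}$. Replace $Z_{t-l}$ throughout by the $l$th coordinate of $V_t$, $l\le k$, and treat the covariates as part of the past.

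The lag structure enters Proposition 1 in three places. The first is (5), which still holds. The second is the inverse filter, which becomes $c^-=-c$. The third is the moment bound (13) below, which now follows at once by conditioning on the noise. The argument following (9) completes the proof. ∎

## 4. Distribution of the noise in the California model

A hyperbolic density is proportional to $\exp\{-\alpha\sqrt{\delta^2+(x-\mu)^2}+\beta(x-\mu)\}$, with $|\beta|<\alpha$. It is positive and log-concave with a bounded score, so Theorem 1 applies with $n_0=0$. The asymptotic covariance of the Gaussian fit is $I\sigma^2$ times that of $\hat\vartheta$. We now bound this factor from below.

Put $\gamma=\sqrt{\alpha^2-\beta^2}$ and $\zeta=\delta\gamma$, and let $K_j$ denote the modified Bessel functions. The law is a normal variance-mean mixture [17], so its variance is at least the mean of the mixing variable:
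$$\sigma^2\ge\frac{\delta K_2(\zeta)}{\gamma K_1(\zeta)}.$$
Next, $I=E\psi'(Z_1)$, and the substitution $x=\mu+\delta\sinh u$ gives
$$I=\frac{\gamma}{\delta K_1(\zeta)}\int_0^\infty\frac{e^{-\alpha\delta\cosh u}\cosh(\beta\delta\sinh u)}{\cosh^2u}\,du\ge\frac{\gamma\,\mathrm{Ki}_2(\alpha\delta)}{\delta K_1(\zeta)} .$$
Here $\mathrm{Ki}_2(x)=\int_0^\infty e^{-x\cosh u}\cosh^{-2}u\,du=x\{K_1(x)-\int_x^\infty K_0\}$. Since $K_2(\zeta)=K_0(\zeta)+2K_1(\zeta)/\zeta$,
$$I\sigma^2\ge\mathrm{Ki}_2(\alpha\delta)\Big\{\frac{K_0(\zeta)}{K_1(\zeta)^2}+\frac2{\zeta K_1(\zeta)}\Big\}.\tag{10}$$

The estimates in [1] are $\alpha=1.671304$, $\beta=-0.098790$ and $\delta=0.298285$. They give $\alpha\delta<0.5$ and $0.4976<\zeta<0.4977$. Standard values of the Bessel functions and their integrals [18] give $K_0(\zeta)>0.924$, $K_1(\zeta)<1.667$ and $\mathrm{Ki}_2(0.5)>0.506$. Hence
$$I\sigma^2>1.38 .$$

Under this law every coefficient has an asymptotic variance at least 27% smaller than in the Gaussian fit. In asymptotic terms, the Gaussian fit needs more than 1000 days of data to match the precision that $\hat\vartheta$ has with 730.

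Efficiency does not depend on the noise being exactly hyperbolic. This matters, because the Kolmogorov statistic 1.5652 reported in [1] is below the usual 1% critical value but above the 5% value of 1.358. Theorem 1 also provides a test of the restriction $\theta_4=\theta_5=0$ adopted there. Its likelihood ratio statistic has a $\chi_2^2$ limit under the restriction, for every noise law satisfying (B).

## 5. Conclusions

The coefficients and the noise law of an ARMA model can be fitted in one maximization, with no parametric family and no smoothing parameter. The coefficients are then estimated with the same asymptotic precision as if the noise law were known. Tests and confidence regions follow from chi-square tables.

The results are asymptotic and concern the global maximizer for fixed orders. We have not refitted the California data, and, like [1], we treat the deseasonalized series as stationary. Kernel-based adaptive estimators also cover noise that is not log-concave. For such noise Chen's estimator remains consistent [8], but its limit law is not determined here.

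## Appendix: Bounds for rank statistics

Below, $C$ denotes constants that do not depend on $n$, $l$, $c$ or $J$, and $\|\cdot\|_r$ is the $L^r$ norm of a random variable.

**The envelope bound.** We first show that
$$\kappa:=\sup_{1/n\le u\le1-1/n}\hat J(u)/J_0(u)=O_P(1).\tag{11}$$
Let $U_{(i)}=F(Z_{(i)})$. Represent these uniform order statistics as normalized sums of exponential variables. The strong law then gives a random $K\ge1$, $K=O_P(1)$, such that
$$U_{(i)}\le\frac{Ki}n\ \text{ for all }i,\qquad U_{(j)}-U_{(i)}\ge\frac{j-i}{Kn}\ \text{ whenever }j-i\ge\frac j{16}.$$

Fix $u\in[4/n,1/4]$ and suppose that $\hat J(u)>6\lambda J_0(u)$ for some $\lambda>0$. Put $W(v)=\lambda J_0(u)(1+v/u)$ and $\Phi=(\hat J-W)_+$. Apply (2) to $\min(\hat J,W)\in\mathcal J$ and subtract from $D_{\hat J}(Z)=1$:
$$\int\Phi\,d\nu_Z\le\int\Phi/\hat J\le\int\Phi/W .$$
Let $\tau=\frac12\sup\Phi$, so that $\min(\Phi,\tau)\le\Phi\le2\min(\Phi,\tau)$. Integrating over levels, we find $y\in(0,\tau)$ for which the interval $(v_1,v_2)=\{\Phi>y\}$ satisfies
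$$\nu_Z\big((v_1,v_2)\big)\le2\int_{v_1}^{v_2}\frac{dv}{W(v)}=\frac{2u}{\lambda J_0(u)}\log\frac{u+v_2}{u+v_1}.$$

This interval cannot be short. On $[u,2u]$ we have $\hat J\ge\hat J(u)/2>W$, so $\{\Phi>0\}$ is an interval containing $[u,2u]$. Since $\Phi$ is concave there and $y<\tau$, the interval $(v_1,v_2)$ has at least half its length. Thus $v_2-v_1\ge\max(u/2,v_2/4)$.

Take $i=\lfloor nv_1\rfloor+1$ and $j=\lceil nv_2\rceil$. Then $j-i\ge n(v_2-v_1)/2\ge j/16$. Concavity gives $J_0(v)\le2J_0(u)(1+v/u)$ for all $v$. Therefore
$$\nu_Z\big((v_1,v_2)\big)=\int_{U_{(i)}}^{U_{(j)}}\frac{dv}{J_0(v)}\ge\frac u{2J_0(u)}\log\Big(1+\frac{v_2-v_1}{4K^2(u+v_1)}\Big)\ge\frac u{8K^2J_0(u)}\log\frac{u+v_2}{u+v_1}.$$
The two bounds force $\lambda\le16K^2$. So $\hat J\le96K^2J_0$ on $[4/n,1/4]$. Concavity extends this to $[1/n,1/2]$ with a larger constant, and reflection gives (11).

**Convergence of the scores.** Next we show that
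$$\frac1n\sum_i\{na_i(\hat J)-\psi(Z_{(i)})\}^2\to_P0.\tag{12}$$
By (F2), almost surely $\hat J\to J_0$ pointwise. By concavity, $na_{\lceil nu\rceil}(\hat J)\to-J_0'(u)$ for almost every $u$. By (1) and (11), these step functions are bounded by $C\kappa J_0(u)/\{u(1-u)\}$, and $J_0(u)/\{u(1-u)\}$ is square integrable by Hardy's inequality. Dominated convergence, on the events where $\kappa$ is below a given constant, gives convergence in $L^2(0,1)$ in probability.

The function $\psi(Z_{(\lceil nu\rceil)})$ is the empirical quantile function of the square integrable variables $\psi(Z_t)$. It therefore has the same $L^2$ limit, and (12) follows.

**Sums ordered by rank.** Fix $l$, and let $y_i=Z_{t-l}$ for the $t$ with $R_t=i$, so that $N_l(J)=\sum_ia_i(J)y_i$. Let $b\in\mathbb R^n$ be a function of the order statistics of $Z$ with $\sum b_i^2\le1$, and let $S$ be a fixed set of indices. We claim that
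$$\Big\|\sum_ib_iy_i\Big\|_2\le Cl,\qquad\Big\|\sum_{i\in S}y_i\Big\|_4\le Cl\sqrt{|S|}.\tag{13}$$

Both sums have the form $\sum_tv_tZ_{t-l}$, with $v_t=b_{R_t}$ or $v_t=1\{R_t\in S\}$. The terms with $t\le l$ contribute at most $Cl$. Split $\{1,\dots,n\}$ into two classes of size at least $\lfloor n/2\rfloor$ so that $t$ and $t-l$ always lie in different classes. This is possible because these pairs form disjoint paths. It suffices to bound the sum over $t>l$ in the first class.

Condition on the variables of the first class and on the unordered values of the second. This fixes the weights $v_t$ in the sum, and the $Z_{t-l}$ become draws without replacement from the second class. Let $\bar z$, $m_2$ and $m_4$ be the mean and the central moments of that class. Write the sum as
$$\bar z\sum v_t+\sum v_t(Z_{t-l}-\bar z).$$
For the first part, $\|\bar z\|_4\le Cn^{-1/2}$ and $|\sum v_t|\le(n\sum v_t^2)^{1/2}$. The second part has conditional second moment at most $2m_2\sum v_t^2$. For indicator weights its conditional fourth moment is at most $3m_4|S|^2$, because convex moments without replacement are bounded by those with replacement [19, Theorem 4]. This proves (13).

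**Proof of Lemma 2.** We treat the indices $i\le n'=\lfloor n/2\rfloor$. The others are handled by reflection.

Let $M=\lfloor n'^{1/6}\rfloor$. Put $s_m=m^6$ for $0\le m<M$, $s_M=n'$ and $u_m=s_m/n$. The block $B_m=(s_{m-1},s_m]$ has length of order $m^5$. Let $S_m$ be the largest absolute partial sum of the $y_i$ within it.

If the fourth moment of every sum of $k$ consecutive terms is at most $Kk^2$, then the fourth moment of the maximal partial sum over $k$ terms is at most $CKk^2$ [20]. So (13) gives $ES_m^4\le Cl^4m^{10}$. Hence $\xi=\max_mm^{-14/5}S_m$ satisfies $\|\xi\|_4\le Cl$.

Put $b_i=a_i(J)-a_i(\hat J)$. Summation by parts on a block gives
$$\Big|\sum_{i\in B_m}b_iy_i\Big|\le S_m\{|\bar b_m|+2V_m(J)+2V_m(\hat J)\},$$
where $V_m(J)=a_{s_m}(J)-a_{s_{m-1}+1}(J)$, and the block mean is
$$\bar b_m=\frac{(J-\hat J)(u_{m-1})-(J-\hat J)(u_m)}{|B_m|}.$$
We have $V_1=0$, and $\sum_{m'>m}V_{m'}(J)\le CJ(u_m)/s_m$ by (1) and the monotonicity of $J(u)/u$. Thus $\sum_mm^{14/5}V_m(J)\le C\sum_mm^{-21/5}J(u_m)$. Summing over the blocks,
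$$\Big|\sum_{i\le n'}b_iy_i\Big|\le C\xi\sum_{m=1}^M\big\{m^{-11/5}|J-\hat J|(u_m)+m^{-21/5}\hat J(u_m)\big\}.\tag{14}$$
The same computation with $\hat J$ replaced by $0$ proves (i).

For (ii) we turn $\Pi(J)$ into a pointwise bound. Let $\chi=\log(J/\hat J)$ and $u\le2/3$. By concavity, $|\chi'(v)|\le1/v+1/(1-v)\le6/u$ on $[u/2,u]$. With $\tau=\min(1,|\chi(u)|)$, it follows that $|\chi|\ge\tau/2$ on $[u-\tau u/12,u]$. Therefore
$$\Pi(J)\ge c_0\,nu\,\tau^3$$
for an absolute constant $c_0\in(0,1)$.

Put $s_*=\{1+\Pi(J)\}/c_0$ and $u_*=s_*/n$. Then $u_*\ge1/n$, and $u_*\to0$ uniformly over the $J$ considered. For $u_*\le u\le2/3$ the last display gives $\tau<1$ and
$$|J-\hat J|(u)\le2(u_*/u)^{1/3}\hat J(u).$$
For $u\le u_*$, (1) then gives $|J-\hat J|(u)\le9\hat J(u_*)$.

Combining these bounds with (11) and (6), we obtain for every $m$
$$\sqrt n\,\hat J(u_m)\le C\kappa\,\omega(u_m)m^3,\qquad\sqrt n\,|J-\hat J|(u_m)\le C\kappa\sqrt{s_*}\,\{\omega(u_*)+m\,\omega(u_m)\}.$$
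So (14) yields
$$\sqrt n\Big|\sum_{i\le n'}b_iy_i\Big|\le C\kappa\,\xi\sqrt{s_*}\Big\{\omega(u_*)+\sum_{m=1}^Mm^{-6/5}\omega(u_m)\Big\}.$$
The expression in braces tends to zero by dominated convergence. With the reflected half, this bounds $\sqrt n|N_l(J)-N_l(\hat J)|$ as required.

Finally, $\sqrt nN_l(\hat J)-T_l=\sum b_i^0y_i$, where $b_i^0=n^{-1/2}\{na_i(\hat J)-\psi(Z_{(i)})\}$. The vector $b^0$ is a function of the order statistics, and its length is $o_P(1)$ by (12). By (13), the sum equals this length times a variable of $L^2$ norm at most $Cl$. Take for $\xi_l$ a constant multiple of the sum of that variable's modulus and the two variables $\xi$. Then $E\xi_l\le Cl$, which completes the proof. ∎

**Proof of Lemma 3.** We may assume $\varepsilon_n\ge n^{-1/2}$. Put
$$g_t(x,w)=(x+w-Z_t)_+1\{Z_t>x\},\qquad g_t^-(x,w)=(Z_t-x-w)_+1\{Z_t\le x\}.$$
Applying (4) to $Q_e$ gives a version of Knight's identity [21]:
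$$H_k=\min_s\sum_t(g_t+g_t^-)(Z_{(k)},s+d_t).\tag{15}$$

Let $A=\sigma(\sum_l\rho^{2l})^{1/2}$, and let $r$ run over the numbers $2^jn^{-1/2}\le2\varepsilon_n$, $j\ge0$. We claim that
$$\sum_tg_t(x,s+d_t)=\frac{f(x)}2\sum_t(s+d_t)_+^2+o_P(1)\,nr^2,\tag{16}$$
uniformly over $r$, $\|c\|\le r$, $|s|\le Ar$ and $x$ in a compact interval. The mirror statement for $g_t^-$ has the same proof.

Let $Y_t=1+\sum_l\rho^{l/2}|Z_{t-l}|$, which has bounded sixth moments, and fix $\epsilon\in(0,1)$. The ball $\|c\|\le1$ is totally bounded in the norm $\sup_l\rho^{-l/2}|c_l|$. So there is a finite set of pairs $(s',c')$, with $|s'|\le A$ and $\|c'\|\le1$, such that each admissible $(s,c)$ satisfies, for one of them,
$$|s+d_t(c)-r\{s'+d_t(c')\}|\le\epsilon rY_t\quad\text{for all }t.$$
This set does not depend on $n$ or $r$. Let $x'\le x\le x''$ be neighbors in a grid of mesh $\epsilon r$, and put $w_t^\pm=r\{s'+d_t(c')\pm2\epsilon Y_t\}$. Then
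$$g_t(x'',w_t^-)\le g_t(x,s+d_t)\le g_t(x',w_t^+).$$

For predictable $w$, the conditional $j$th moment of $g_t(x,w)$ given the past is at most $|w|^{j+1}\sup f$. By Rosenthal's inequality for martingales [22, Theorem 2.12], the conditionally centered sum of a bracket has fourth moment at most $C(n^2r^6+nr^5)\le Cn^2r^6$. It exceeds $\epsilon nr^2$ in modulus with probability at most $C_\epsilon n^{-2}r^{-2}$. There are at most $C_\epsilon/r$ brackets for each $r$, so the total probability is at most $C_\epsilon\sum_rn^{-2}r^{-3}=O(n^{-1/2})$.

The conditional mean of $g_t(x,w)$ is $\int_0^{w_+}(w-y)f(x+y)\,dy$. Let $\varpi$ be the modulus of continuity of $f$, which is bounded and vanishes at $0+$. The conditional means of the brackets differ from $\frac12f(x)(s+d_t)_+^2$ by at most
$$Cr^2Y_t^2\{\epsilon+\varpi(C\varepsilon_nY_t)\}.$$
After summation over $t$ and division by $nr^2$, this bound is free of $r$ and has expectation at most $C\epsilon+o(1)$. Since $\epsilon$ is arbitrary, (16) follows.

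Now take the smallest admissible $r\ge\|c\|$, so that $nr^2\le4(1+n\|c\|^2)$. With probability tending to one, all the $Z_{(k)}$ considered lie in a fixed compact interval. For $|s|\le Ar$, (16), its mirror statement and (5) bound the sum in (15) from below by
$$\tfrac n2f(Z_{(k)})\sigma^2|c|^2-o_P(1)\,nr^2 .$$
For $s>Ar$, the sum is at least $\sum_tg_t(Z_{(k)},Ar+d_t)$. By (16), Jensen's inequality and (5), this is at least $\frac n2f(Z_{(k)})A^2r^2-o_P(1)nr^2$, and $A^2r^2\ge\sigma^2|c|^2$. The case $s<-Ar$ is symmetric.

Finally, $f(Z_{(k)})=J_0(U_{(k)})=J_0(k/n)+o_P(1)$ uniformly in $k$. ∎
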